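\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,times}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\vt}{\vartheta}
\newcommand{\vp}{\varphi}
\newcommand{\ep}{\epsilon}
\newcommand{\dG}{d\Gamma}
\DeclareMathOperator{\rIm}{Im}
\DeclareMathOperator{\rRe}{Re}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\thesection}{\Roman{section}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

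\begin{document}

\title{Ground State and Resonances in Non-relativistic QED\\ at Arbitrary Coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the standard model of non-relativistic QED below the ionization threshold, with no restriction on the coupling constant. We prove that the point spectrum is locally finite, that there is no singular continuous spectrum, and that matrix elements of the resolvent continue analytically across the real axis, apart from cuts starting at the eigenvalues. When the coupling constant is varied around any real value, a simple or symmetry-protected eigenvalue turns into a resonance or an eigenvalue which depends on it analytically. In particular, the ground state energy of the spinless hydrogen atom is real analytic at all couplings.
\end{abstract}

\section{Introduction}\label{sec-I}

\textbf{Problem and outline of the results}. An atom coupled to the quantized radiation field is described by the Hamiltonian
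\begin{equation}\label{Hsm}
H^{SM}_g=\sum_{j=1}^N\frac1{2m_j}\Big[(p_j+gA(x_j))^2+g\,\boldsymbol{\sigma}_j\cdot B(x_j)\Big]+V(x)+H_f ,
\end{equation}
whose ingredients are defined below. Sigal \cite[Theorems I.1 and I.2]{Sigal} proved that, for small $g$, isolated eigenvalues of the particle system turn into a ground state and resonances of \eqref{Hsm} (without the spin term). He also proved that matrix elements of the resolvent continue into the lower half-plane, outside of wedges attached to these points. In this paper we remove the assumption that $g$ is small. We construct the continuation for every real $g$, with half-lines in place of wedges, and we develop the perturbation theory of eigenvalues around an arbitrary real $g_0$ instead of $g_0=0$.

Much is known at small coupling. A second construction of the resonances is given in \cite{BBP}, and the resolvent near them is studied in \cite{AFFS}. Absolute continuity of the spectrum is proven in \cite{BFS,BFSS,FGS}. Analyticity of the ground state is proven in \cite{GH} in the dipole approximation and in \cite{HH2} for minimal coupling. Analyticity of resonances is proven in \cite{BDH,HL1,HL2} for couplings linear in the field.

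At arbitrary coupling one knows that \eqref{Hsm} is self-adjoint \cite{Hi2,HH1}, that states below the ionization threshold are localized \cite{Gr}, that a ground state exists \cite{GLL,LL}, and that it is unique for one spinless particle \cite{Hi1,Matte}. For confined systems coupled linearly to the field, Mourre theory gives local finiteness of the point spectrum and absence of singular continuous spectrum \cite{GGM,Moller}, as well as second order perturbation theory \cite{FMS}. It does not give analytic continuations. To our knowledge, none of the statements in the abstract was known for \eqref{Hsm} beyond small coupling.

\textbf{Standard model}. The state space is $\cH=\cH_p\otimes\cF$. Here $\cH_p$ is $L^2(\RR^{3N};\CC^{2^N})$, or a subspace of it singled out by the statistics of identical particles, $p_j=-i\nabla_{x_j}$, and $\boldsymbol\sigma_j$ are the Pauli matrices of the $j$-th particle. Spinless particles are allowed as well; then the spin term is dropped. Next, $\cF$ is the bosonic Fock space over $\fh=L^2(\RR^3\times\{1,2\})$. We include the polarization index in the variable $k$, and the sum over it in $\int dk$. With $\phi(f):=a^*(f)+a(f)$,
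\[
A(y)=\phi\big(\chi(k)|k|^{-1/2}\be(k)e^{-ik\cdot y}\big),\qquad B=\operatorname{curl}A,\qquad H_f=\dG(|k|).
\]
The polarization vectors $\be(k)$ are real, orthonormal, transversal and homogeneous of degree $0$. Throughout the paper we assume:
\begin{itemize}
\item[(UV)] $\chi(k)=\chi(|k|)$ is real and extends analytically to a sector $|\arg w|<\theta_0$, in which $|\chi(w)|\le C(1+|w|)^{-3}$.
\item[(V)] $V$ is real, leaves $\cH_p$ invariant, and is $\Delta$-bounded with relative bound $0$.
\item[(DA)] $\theta\mapsto V(e^\theta x)(1-\Delta)^{-1}$ extends analytically to the disc $|\theta|<\theta_0$.
\end{itemize}
These conditions hold for $\chi(k)=e^{-|k|^2/K^2}$, with any $K$, and for the Coulomb potential of an atom with its nucleus at the origin. There is no infrared regularization.

For every real $g$ the operator $H^{SM}_g$ is self-adjoint on $D:=D(p^2+H_f)$ and bounded below. Let $E_{gs}(g)$ be the bottom of its spectrum. The \emph{ionization threshold} is (see \cite{Gr})
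\[
\Sigma(g):=\lim_{R\to\infty}\inf\big\{\la u,H^{SM}_gu\ra \,:\, u\in D,\ \|u\|=1,\ u=0\text{ for }|x|<R\big\}.
\]

\textbf{Resonances}. We follow the definition in \cite{Sigal}. Let $U_\theta=e^{i\theta T}$ be the unitary group implementing $x\to e^\theta x$, $k\to e^{-\theta}k$, and let $e^{igY}$ be the generalized Pauli-Fierz transformation of Section \ref{sec-II}. The family
\[
H_{g,\theta}:=U_\theta\, e^{igY}H^{SM}_ge^{-igY}\,U_\theta^{-1}
\]
extends analytically to complex $(g,\theta)$ near $\RR\times\{0\}$. \emph{Resonances} are non-real eigenvalues of $H_{g,i\vt}$, with $g$ real and $\vt>0$. They appear as singularities of continuations of
\[
F_g(z):=\la\Psi,(H^{SM}_g-z)^{-1}\Phi\ra,\qquad \Psi,\Phi\in\cD:=\bigcup_{n,a>0}\Ran\big(\one_{N_f\le n}\one_{|T|\le a}\big),
\]
from the upper half-plane $\CC^+$. Here $N_f$ is the photon number operator, and $\cD$ is the dense set used in \cite{Sigal}.

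\textbf{Main results}. The first theorem concerns a fixed value of the coupling constant.

\begin{theorem}\label{thm-1}
Let $g\in\RR$ be arbitrary and let $\nu<\Sigma(g)$.

(i) In $(-\infty,\nu]$ the operator $H^{SM}_g$ has finitely many eigenvalues $\ep_j$, each of finite multiplicity, and no singular continuous spectrum. If $E_{gs}(g)\le\nu$, then $E_{gs}(g)$ is one of the $\ep_j$.

(ii) For every sufficiently small $\vt>0$ there is $\delta>0$ such that, for all $\Psi,\Phi\in\cD$, the function $F_g$ continues analytically from $\CC^+$ to
\begin{equation}\label{domain}
\{\rRe z<\nu,\ \rIm z>-\delta\}\setminus\bigcup_j\big(\ep_j+e^{-i\vt}[0,\infty)\big).
\end{equation}
As $z\to\ep_j$ in this domain, $(\ep_j-z)F_g(z)\to\la\Psi,\one_{\{\ep_j\}}(H^{SM}_g)\Phi\ra$.

(iii) For every sufficiently small $\vt>0$, each $z_*=\ep_j$ is an eigenvalue of $H_{g,i\vt}$ of the same multiplicity. Let $\Delta(z):=\dist(z,z_*+e^{-i\vt}[0,\infty))$. There are $b,C>0$ such that the resolvent exists and satisfies
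\begin{equation}\label{cusp}
\|(H_{g,i\vt}-z)^{-1}\|\le \frac{C}{\Delta(z)}\qquad\text{if }\ 0<|z-z_*|\le b,\quad \Delta(z)\ge C|z-z_*|^{3/2}.
\end{equation}
\end{theorem}

The second theorem follows an eigenvalue as $g$ varies. As in \cite{HL1}, we allow degeneracies that are enforced by a symmetry:
\begin{itemize}
\item[(Sym)] The eigenvalue is simple; or its eigenspace is irreducible under a group of rotations (of positions, spins and photons) which leave $V$ invariant; or it is a Kramers doublet, i.e.\ the particles have spin, $N$ is odd and the multiplicity is $2$.
\end{itemize}

\begin{theorem}\label{thm-2}
Let $g_0\in\RR$ be arbitrary. Let $\ep<\Sigma(g_0)$ be an eigenvalue of $H^{SM}_{g_0}$, of multiplicity $d$, satisfying (Sym). There is a function $\ep(g)$, analytic near $g_0$, with $\ep(g_0)=\ep$ and the following property. For every sufficiently small $\vt>0$ there are $b>0$ and a complex neighbourhood of $g_0$ such that, for $g$ in this neighbourhood:

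(i) $\ep(g)$ is an eigenvalue of $H_{g,i\vt}$ of multiplicity $d$, and \eqref{cusp} holds with $z_*=\ep(g)$.

(ii) If $g$ is real, then $\rIm\ep(g)\le0$, and $F_g$ continues analytically from $\CC^+$ to the disc $|z-\ep(g)|<b$ without the wedge
\[
S_g:=\{\ep(g)+re^{-i\alpha}\,:\, r\ge0,\ \vt/2\le\alpha\le3\vt/2\}.
\]
In this domain $(\ep(g)-z)F_g(z)$ converges, as $z\to\ep(g)$, to a sesquilinear form in $\Psi,\Phi$ of rank $d$. Either $\ep(g)$ is a resonance, or it is an eigenvalue of $H^{SM}_g$ of multiplicity $d$. The spectrum of $H^{SM}_g$ in $(\ep-b/2,\ep+b/2)\setminus\{\ep(g)\}$ is purely absolutely continuous.

(iii) If $\ep=E_{gs}(g_0)$ and $g$ is real, then $\ep(g)=E_{gs}(g)$.

(iv) Suppose that all eigenvalues of $H^{SM}_{g_0}$ in $(-\infty,\nu]$, $\nu<\Sigma(g_0)$, satisfy (Sym). Then, for real $g$ near $g_0$, $F_g$ continues to $\{\rRe z<\nu,\ \rIm z>-\delta\}$ without the corresponding wedges, with $\delta>0$ independent of $g$.
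\end{theorem}

\begin{corollary}\label{cor-H}
For one spinless particle with $V(x)=-Z/|x|$, $Z>0$, and $\chi(k)=e^{-|k|^2/K^2}$, the function $E_{gs}$ is real analytic on all of $\RR$.
\end{corollary}

\textit{Discussion}.

(i) For $g_0=0$, Theorem \ref{thm-2} gives the ground state and the resonances of \cite{Sigal} for eigenvalues satisfying (Sym), now with spin and as convergent power series in $g$. Conjugation by $(-1)^{N_f}$ shows that these series are even, so that $\ep(g)=\ep+O(g^2)$.

(ii) Since $\rIm\ep(g)$ is real analytic, an eigenvalue satisfying (Sym) either persists for all real $g$ near $g_0$, or becomes a resonance for all real $g\ne g_0$ near $g_0$.

(iii) Theorem \ref{thm-1} needs no assumption on multiplicities. However, we do not follow the splitting of an accidentally degenerate eigenvalue as $g$ varies. (For $g_0=0$ this case is included in the statement of \cite[Theorem I.1]{Sigal}; the proof there is written for simple eigenvalues.)

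(iv) Part of our proof is a compactness argument. It gives no numerical values for $\vt$, $\delta$ and $b$, and we make no claim about the spectrum of $H_{g,i\vt}$ deeper in the lower half-plane.

\textbf{Approach}. The constructions in \cite{Sigal,BBP} use small $g$ to control the deformed Hamiltonian at a first energy scale, by comparison with the decoupled system. We replace this comparison by a description of the approximate eigenvectors of the \emph{self-adjoint} Hamiltonian. A Hardy inequality shows that such vectors keep only boundedly many photons near the atom. Consequently they look, near the atom, like mixtures of true eigenvectors, and the commutator with the generator of dilations measures exactly the energy of the photons that have escaped. This gives the first scale, with the angle $\vt$ as the small parameter. From there we lower an infrared cut-off step by step. For a degenerate eigenvalue, self-adjointness is used again at every step, to prevent the approximating eigenvalues from splitting.

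Several tools are borrowed. The generalized Pauli-Fierz transformation is due to \cite{Sigal}, and we use the form given to it in \cite{BBP}. The iteration over infrared cut-offs is Pizzo's method \cite{Pizzo,BFP}, which was adapted to resonances, with the help of the maximum principle, in \cite{BBP}. Our photon number bound is a counterpart, for approximate eigenvectors, of the bounds obtained for eigenvectors from the generator of radial translations in \cite{Skibsted,GGM}. The discretization of photon momenta goes back to \cite{GJ}, and our use of partial traces is in the spirit of \cite{DG,Lewin}.

\textbf{Organization of the paper}. Sections \ref{sec-II} and \ref{sec-III} introduce the transformed and the deformed Hamiltonians. Sections \ref{sec-IV}--\ref{sec-VI} analyze approximate eigenvectors. Section \ref{sec-VII} describes the deformed Hamiltonian near an eigenvalue, and Section \ref{sec-VIII} completes the proofs. Appendix A contains a perturbation lemma, Appendix B treats the symmetries, and the Supplement lists the facts about Fock space that we use.

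\section{Generalized Pauli-Fierz Transformation}\label{sec-II}

The masses enter only as fixed positive factors, so we put $2m_j=1$. We write $p_l=-i\partial_l$, $l=1,\dots,3N$, for the components of the momenta, $\hat k=k/|k|$, and
\[
\|u\|_D:=\|(p^2+H_f+1)u\|,\qquad \|f\|_\omega:=\|(1+|k|^{-1/2})f\|_\fh .
\]
We use the following theorem of Hasler and Herbst \cite{HH1}. Let $\omega(k)>0$ be a dispersion law. If $G_l$, $\omega G_l$ and $\partial_lG_l$ are bounded functions of $x$ in the norm $\|(1+\omega^{-1/2})\,\cdot\,\|_\fh$, then $\sum_l(p_l+\phi(G_l))^2+\dG(\omega)$ is self-adjoint on $D(p^2+\dG(\omega))$. All other terms of the Hamiltonians below are infinitesimally bounded with respect to $p^2+H_f$.

Fix a real $\eta\in C_c^\infty([0,\infty))$ with $\eta=1$ near $0$, and set
\[
b(y):=\sum_{j=1}^N\eta(|y_j|)\,\be(k)\cdot y_j,\qquad f_x(k):=\chi(k)|k|^{-3/2}\,b(|k|x),\qquad Y:=\phi(f_x).
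\]
The quantities $\|f_x\|$, $\||k|f_x\|_\omega$ and $\|\partial_lf_x\|_\omega$ are bounded in $x$. Hence $e^{\pm igY}$ preserves the form domain of $p^2+H_f$. Viewed as transversal vector fields, $f_x$, $\partial_lf_x$ and the coupling functions of $A$ and $B$ all satisfy $\overline{f(-k)}=f(k)$, so the corresponding field operators commute. Therefore conjugation by $e^{igY}$ fixes $A$ and $B$, and it maps
\[
p_l\mapsto p_l-g\phi(\partial_lf_x),\qquad H_f\mapsto H_f-g\phi(i|k|f_x)+g^2\||k|^{1/2}f_x\|^2 .
\]
This gives
\begin{equation}\label{Hg}
H_g:=e^{igY}H^{SM}_ge^{-igY}=\sum_l\big(p_l+g\phi(G_l)\big)^2+g\phi(G_0)+V+g^2V_1+H_f,
\end{equation}
where $V_1(x)=\int\chi(k)^2|k|^{-2}b(|k|x)^2dk$ and
\[
G_l=\chi(k)|k|^{-1/2}b_l(|k|x),\qquad G_0=\chi(k)|k|^{-1/2}\big(-ib(|k|x)+|k|\,b_{\rm s}(|k|x)\big).
\]
Here, if $l$ labels the $a$-th coordinate of the $j$-th particle,
\[
b_l(y)=\be_a(k)e^{-i\hat k\cdot y_j}-\partial_lb(y),\qquad b_{\rm s}(y)=-i\sum_j\boldsymbol\sigma_j\cdot(\hat k\times\be(k))\,e^{-i\hat k\cdot y_j}.
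\]
The right side of \eqref{Hg} is self-adjoint on $D$, so \eqref{Hg} holds for the operators and not only for their forms. Since $e^{igY}$ acts pointwise in $x$, it does not change $\Sigma(g)$.

The functions $b,b_l,b_{\rm s}$ are smooth in $y$ and bounded together with their derivatives. They do not depend on $|k|$, and
\begin{equation}\label{b0}
b(0)=b_l(0)=0 .
\end{equation}

\section{Complex Deformation and Infrared Cut-off}\label{sec-III}

From now on we fix $g_0\in\RR$ and $\nu<\Sigma(g_0)$, and we write $H:=H_{g_0}$ and $\tau=(g,\theta)$. Unless stated otherwise, constants $C$ depend only on $g_0$, $\nu$ and the model.

The product $|k|x$ is invariant under dilations. Hence $H_\tau=U_\theta H_gU_\theta^{-1}$ is obtained from \eqref{Hg} by the replacements $p\to e^{-\theta}p$, $H_f\to e^{-\theta}H_f$, $V(x)\to V(e^\theta x)$,
\[
V_1\to e^{-\theta}\int\chi(e^{-\theta}k)^2|k|^{-2}b(|k|x)^2dk,\qquad \phi(G)\to\phi_\theta(G):=a^*(G^\theta)+a(G^{\bar\theta}).
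\]
Here $G^\theta$ arises from $G$ by replacing $\chi(k)$ with $e^{-\theta}\chi(e^{-\theta}k)$ and $b_{\rm s}$ with $e^{-\theta}b_{\rm s}$. By (UV), (DA) and \eqref{std}, these formulas define an analytic function of $\tau$, for $|\theta|<\theta_0$, with values in the bounded operators from $D$ to $\cH$.

Let $G$ be one of $G_l^\theta$, $\partial_lG_l^\theta$, $G_0^\theta$, or a $\theta$-derivative of one of them, with $|\theta|\le\theta_0/2$. By (UV), the Cauchy estimates and \eqref{b0},
\begin{align}
|G(x,k)|&\le C|k|^{-1/2}(1+|k|)^{-2}\min\big(1,|k|(1+|x|)\big),\label{G1}\\
|\partial_{|k|}G(x,k)|&\le C|k|^{-1/2}(1+|k|)^{-2}(1+|x|).\label{G2}
\end{align}

For $\sigma\ge0$ let $H^\sigma_\tau$ be obtained from $H_\tau$ by multiplying $G_l$ and $G_0$ by $\one_{|k|>\sigma}$. The term $V_1$ is left unchanged, and $H^0_\tau=H_\tau$. Since $\|\one_{|k|\le\sigma}G\|_\omega\le C\sigma^{1/2}$, we have
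\begin{equation}\label{close}
\|H^\sigma_\tau-H_\tau\|_{D\to\cH}\le C\sigma^{1/2},\qquad \|H_\tau-H\|_{D\to\cH}\le C(|g-g_0|+|\theta|).
\end{equation}
We always take $\sigma\le\sigma_*$ and $\tau$ near $(g_0,0)$, with $\sigma_*\le 1$ and the neighbourhood sufficiently small. Then $H^\sigma_\tau$ is a small relatively bounded perturbation of $H$. So it is closed on $D$, and $(H^\sigma_\tau)^*=H^\sigma_{\bar\tau}$.

Let $\Gamma_\sigma$ be the projection onto the states that contain no photon with $|k|\le\sigma$, and let $\cH_\sigma:=\Ran\Gamma_\sigma$. Then $\cH=\cH_\sigma\otimes\cF(\one_{|k|\le\sigma}\fh)$ and
\begin{equation}\label{tensor}
H^\sigma_\tau=K^\sigma_\tau\otimes\one+e^{-\theta}\,\one\otimes H_f,\qquad K^\sigma_\tau:=H^\sigma_\tau|_{\cH_\sigma}.
\end{equation}
We extend bounded operators on $\cH_\sigma$ to $\cH$ by zero. Diagonalizing $H_f$ in the second factor, we see that a bound on $(K^\sigma_\tau+e^{-\theta}s-z)^{-1}$ which is uniform in $s\ge0$ gives the same bound on $(H^\sigma_\tau-z)^{-1}$.

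The next lemma is an Agmon type estimate (cf.\ \cite{Gr}). Put
\[
\la x\ra:=(1+\delta_0^2|x|^2)^{1/2},\qquad w_s(x):=\frac{s\la x\ra}{1+s\la x\ra},\qquad 0<s\le1,
\]
where the small constant $\delta_0>0$ is fixed in the proof.

\begin{lemma}\label{lem-loc}
For $\rRe z\le\nu$ and $u\in D$,
\begin{align}
\|u\|_D&\le C\big(\|(H^\sigma_\tau-z)u\|+\|u\|\big),\label{apriori}\\
\|w_su\|_D&\le C\big(\|(H^\sigma_\tau-z)u\|+s\|u\|\big).\label{loc}
\end{align}
\end{lemma}

\begin{proof}
Choose $\nu'\in(\nu,\Sigma(g_0))$. Let $j_0^2+j_1^2=1$ be a smooth radial partition of unity, with $j_0=1$ for $|x|\le R$, $j_0=0$ for $|x|\ge2R$, and gradients $O(R^{-1})$. The IMS formula reads $H=j_0Hj_0+j_1Hj_1-O(R^{-2})$. It gives $H+Mj_0^2\ge\nu'$ if $R$ and $M$ are large. By the spectral theorem and then \eqref{close},
\[
\|u\|_D\le C\|(H^\sigma_\tau+Mj_0^2-z)u\|\qquad\text{for all }\rRe z\le\nu .
\]
This implies \eqref{apriori}. Now apply it to $w_su$. The first and second derivatives of $w_s$ are bounded by $C\delta_0w_s$, uniformly in $s$. Hence $\|[H^\sigma_\tau,w_s]u\|\le C\delta_0\|w_su\|_D$, and this term is absorbed if $\delta_0$ is small. Finally, $w_s\le1$ and $j_0^2w_s\le Cs$.
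\end{proof}

\begin{lemma}\label{lem-IR}
For $0\le\sigma',\sigma''\le\sigma$, $\rRe z\le\nu$ and $u\in D$,
\[
\|(H^{\sigma'}_\tau-H^\sigma_\tau)u\|\le C\sigma^{1/2}\big(\|(H^{\sigma''}_\tau-z)u\|+\sigma\|u\|\big).
\]
\end{lemma}

\begin{proof}
Let $G':=\one_{\sigma'<|k|\le\sigma}G$ and $\pi^\sigma_l:=e^{-\theta}p_l+g\phi_\theta(\one_{|k|>\sigma}G_l)$. Then
\[
H^{\sigma'}_\tau-H^\sigma_\tau=g\sum_l\Big(2\phi_\theta(G_l')\pi_l^\sigma-ie^{-\theta}\phi_\theta(\partial_lG_l')+g\phi_\theta(G_l')^2\Big)+g\phi_\theta(G_0').
\]
By \eqref{G1}, each primed coupling function has $\|\cdot\|_\omega$-norm at most $C\sigma^{1/2}w_\sigma(x)$. Using \eqref{std} and $|\nabla w_\sigma|\le Cw_\sigma$, we find $\|(H^{\sigma'}_\tau-H^\sigma_\tau)u\|\le C\sigma^{1/2}\|w_\sigma u\|_D$. Now apply \eqref{loc} with $s=\sigma$ and the cut-off $\sigma''$.
\end{proof}

We close this section with two standard consequences of dilation analyticity. Let
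\[
H':=-\partial_\theta H_{g_0,\theta}\big|_{\theta=0}.
\]
This operator is symmetric and bounded from $D$ to $\cH$. If $\vp,\tilde\vp$ are eigenvectors of $H$ with the same eigenvalue, then $\la(H_{g_0,\theta}-H)\vp,U_\theta\tilde\vp\ra=0$ for real $\theta$. Dividing by $\theta$ and letting $\theta\to0$ gives the \emph{virial theorem}
\begin{equation}\label{virial}
\la H'\vp,\tilde\vp\ra=0 .
\end{equation}

Next, let $g$ be real, $\rRe z\le\nu$ and $\rIm z=1$. By \eqref{close} and \eqref{apriori}, $H_{g,\theta}-z$ is invertible for all small complex $\theta$. If $U_\theta u$ and $U_\theta v$ extend analytically to $|\theta|<\theta_0$, the identity theorem gives the \emph{Combes identity}
\begin{equation}\label{combes}
\la u,(H_g-z)^{-1}v\ra=\la U_{-i\vt}u,(H_{g,i\vt}-z)^{-1}U_{i\vt}v\ra .
\end{equation}
It persists along every path in $\CC^+$ which starts at such a $z$ and stays in the resolvent set of $H_{g,i\vt}$. For $\Psi\in\cD$ and real $\theta$,
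\[
U_\theta e^{igY}\Psi=e^{ig(a^*(f^\theta_x)+a(f_x^{\bar\theta}))}U_\theta\Psi=:\Psi_{g,\theta},\qquad f^\theta_x:=\chi(e^{-\theta}k)|k|^{-3/2}b(|k|x).
\]
The norm $\|f^\theta_x\|$ is bounded in $x$, and $U_\theta\Psi$ is entire and has boundedly many photons. So the exponential series converges locally uniformly, and $\Psi_{g,\theta}$ is analytic in $(g,\theta)$. Thus, on the same set as \eqref{combes},
\begin{equation}\label{combesF}
F_g(z)=\la\Psi_{g,-i\vt},(H_{g,i\vt}-z)^{-1}\Phi_{g,i\vt}\ra .
\end{equation}

\section{Photon Number of Approximate Eigenvectors}\label{sec-IV}

By a \emph{Weyl sequence at} $\lambda$ we mean a sequence of normalized vectors $\psi_n\in D$ with $(H-\lambda)\psi_n\to0$. We do not require weak convergence to zero, and we always take $\lambda\le\nu$. Such a sequence splits as
\begin{equation}\label{split}
\psi_n=\psi_n'+\psi_n'',\qquad \|\la x\ra\psi_n'\|_D\le C,\qquad \|\psi_n''\|_D\to0 .
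\end{equation}
Indeed, for large $n$ take $s=\|(H-\lambda)\psi_n\|+1/n$ and $\psi_n''=w_s\psi_n$, and use \eqref{loc} and the identity $\la x\ra(1-w_s)=w_s/s$.

The total photon number of a Weyl sequence need not be bounded, because one can add soft photons far from the atom. The next proposition bounds the number of photons that do not escape.

\begin{proposition}\label{prop-N}
Let $Q$ be a finite rank orthogonal projection on $\fh$ whose range consists of functions supported in a shell $0<\rho'\le|k|\le\rho<\infty$. For every Weyl sequence,
\[
\limsup_{n\to\infty}\la\psi_n,\dG(Q)\psi_n\ra\le C\min(\rho^2,1),
\]
where $C$ does not depend on $Q,\rho',\rho$ or the sequence.
\end{proposition}

\begin{proof}
Replacing $\psi_n$ by $\one_{|H-\lambda|\le1}\psi_n$ changes it by $o(1)$ in $D$. Since $\dG(Q)\le H_f/\rho'$, we may therefore assume that $\|(H-\lambda)\psi_n\|_D\to0$.

Choose $\zeta\in C_c^\infty((\rho'/2,2\rho))$ with $0\le\zeta\le1$, $\zeta=1$ on $[\rho',\rho]$ and $|\zeta'(\omega)|\le C/\omega$. Write $k=\omega\hat k$. With $v(k)$ defined in \eqref{v}, consider the following functions of $\omega\in\RR$, with values in $L^2(S^2\times\{1,2\};\cH)$:
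\[
u_n:=\zeta\omega\,a(k)\psi_n,\qquad t_n:=-\zeta\omega\,v(k)\psi_n',\qquad r_n:=\zeta\omega\big(a(k)(H-\lambda)\psi_n-v(k)\psi_n''\big).
\]
In $L^2(d\omega)$ we have $\|u_n\|\le M$, with $M$ depending on $\rho'$, and $\|r_n\|\to0$. By \eqref{G1}, \eqref{G2} and \eqref{split},
\begin{equation}\label{tn}
\|\partial_\omega t_n\|^2\le C\int_0^{2\rho}\omega(1+\omega)^{-4}d\omega\le C\min(\rho^2,1).
\end{equation}

The pull-through formula \eqref{pull} says that $(H-\lambda+\omega)u_n=t_n+r_n$. Let $\hat u(y):=(2\pi)^{-1/2}\int e^{i\omega y}u(\omega)d\omega$. Then
\[
\partial_y\big(e^{i(H-\lambda)y}\hat u_n(y)\big)=ie^{i(H-\lambda)y}\big(\hat t_n(y)+\hat r_n(y)\big).
\]
Fix $0<y_0<L$. For each $n$ there is a point of $[L,2L]$ at which $\|\hat u_n\|\le ML^{-1/2}$. We integrate up to this point and use that $H$ is self-adjoint. For $0\le y\le y_0$ this gives
\[
\|\hat u_n(y)\|\le\int_y^\infty\|\hat t_n(y')\|\,dy'+ML^{-1/2}+(2L)^{1/2}\|r_n\| .
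\]
Negative $y$ are treated in the same way. Now apply Hardy's inequality
\[
\int_0^\infty\Big(\int_y^\infty h(y')\,dy'\Big)^2dy\le4\int_0^\infty y^2h(y)^2dy ,
\]
and let first $n\to\infty$ and then $L\to\infty$. By Plancherel's theorem and \eqref{tn},
\begin{equation}\label{local}
\limsup_{n\to\infty}\int_{|y|\le y_0}\|\hat u_n(y)\|^2dy\le C\min(\rho^2,1)\qquad\text{for every }y_0 .
\end{equation}

Let $(f_i)$ be an orthonormal basis of $\Ran Q$, and let $h_i$ be the Fourier transform in $\omega$ of $\omega f_i(\omega\hat k)$. The $h_i$ are orthonormal, and $a(f_i)\psi_n=\int\bar h_i\hat u_n\,dy\,d\hat k$. We use Bessel's inequality on $|y|\le y_0$ and the Schwarz inequality on $|y|>y_0$:
\[
\Big(\sum_i\|a(f_i)\psi_n\|^2\Big)^{1/2}\le\|\one_{|y|\le y_0}\hat u_n\|+M\Big(\sum_i\|\one_{|y|>y_0}h_i\|^2\Big)^{1/2}.
\]
The sum on the left is $\la\psi_n,\dG(Q)\psi_n\ra$. Let $n\to\infty$ and then $y_0\to\infty$, and use \eqref{local}.
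\end{proof}

Apply this to a constant sequence and take the supremum over $Q$ and $\rho'$. We find that every normalized eigenvector $\vp$ of $H$ with eigenvalue at most $\nu$ satisfies
\begin{equation}\label{soft}
\|(1-\Gamma_\rho)\vp\|\le\la\vp,\dG(\one_{|k|\le\rho})\vp\ra^{1/2}\le C\rho .
\end{equation}

\section{Limits of Approximate Eigenvectors}\label{sec-V}

For an orthogonal projection $q$ on $\fh$ and a normalized $\psi\in\cH$, let $\gamma(q,\psi)$ be the density matrix obtained from $|\psi\ra\la\psi|$ by tracing out the photons in $q^\perp\fh$. We regard it as an operator on $\cH$; see the Supplement. A number is called \emph{dyadic} if it is an integer power of $2$.

\begin{theorem}\label{thm-limit}
Let $(\psi_n)$ be a Weyl sequence at $\lambda\le\nu$. There are orthonormal eigenvectors $\vp_a$ of $H$, with eigenvalues $\lambda_a\le\lambda$, and numbers $c_a>0$ with $\sum_ac_a=1$, such that along a subsequence
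\begin{equation}\label{comm}
\la\psi_n,H'\psi_n\ra\to\sum_ac_a(\lambda-\lambda_a).
\end{equation}
If this limit is zero, then along the same subsequence, for all dyadic $\rho\le1$,
\begin{equation}\label{hard}
\liminf\,\la\vp_1,\gamma(\one_{|k|>\rho},\psi_n)\vp_1\ra\ge c_1-C\rho .
\end{equation}
\end{theorem}

\begin{proof}
\emph{Step 1: discretization.} For $m\ge1$ divide $\{2^{-m}<|k|\le2^m\}$, separately for each polarization, into finitely many cells of diameter at most $4^{-m}$. We require that each cell lies in a shell $\{\rho/2<|k|\le\rho\}$ with $\rho$ dyadic, and that each cell of level $m$ is a union of cells of level $m+1$. Let $Q_m$ be the projection onto the span of the indicator functions of the cells. Let $\omega_m$ be equal to the infimum of $|k|$ on each cell, and to $|k|$ elsewhere. Then $Q_m\le Q_{m+1}$ and $(1-2^{-m})|k|\le\omega_m\le|k|$. Moreover, $Q_m$ commutes with $\omega_m$ and with $\one_{|k|>\rho}$ for dyadic $\rho$. In the norm $\|\cdot\|_\omega$ the $Q_m$ are uniformly bounded and tend strongly to $\one$.

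For $X\in\{H,H'\}$ define $X_m$ by replacing $H_f$ with $\dG(\omega_m)$ and every coupling function $G$ with $Q_mG$. The $X_m$ are symmetric and uniformly bounded from $D$ to $\cH$, and $H_m$ is self-adjoint on $D$. The coupling functions are bounded and continuous in $x$ in the norm $\|\cdot\|_\omega$. Hence $\sup_x\la x\ra^{-1}\|(1-Q_m)G(x,\cdot)\|_\omega\to0$, and \eqref{std} gives
\begin{equation}\label{Xm}
\|(X_m-X)u\|\le\delta_m\|\la x\ra u\|_D,\qquad\delta_m\to0 .
\end{equation}
In particular, $X_mu\to Xu$ for all $u\in D$, and $H_m\to H$ in the strong resolvent sense.

Both $H$ and $H'$ contain $H_f$ with coefficient $1$. Therefore, with respect to the factorization \eqref{fact} for $q=Q_m$,
\begin{equation}\label{decouple}
X_m=X_m|_{\cH(Q_m)}\otimes\one+\one\otimes L_m,\qquad L_m:=\dG(\omega_mQ_m^\perp)\ge0,
\end{equation}
with the same $L_m$ for $X=H$ and for $X=H'$.

\emph{Step 2: a limiting density matrix.} Let $\gamma_{m,n}:=\gamma(Q_m,\psi_n)$ and $\Lambda_m:=p^2+\dG(\omega_m)+1$. Then
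\begin{equation}\label{energy}
\tr(\Lambda_m\gamma_{m,n}\Lambda_m)\le\|\psi_n\|_D^2\le C .
\end{equation}
The operator $\one_{|x|\le R}\Lambda_m^{-1}$ is compact on $\cH(Q_m)$. By \eqref{split}, $\sup_n\|\one_{|x|>R}\psi_n\|\to0$ as $R\to\infty$. Hence for fixed $m$ the $\gamma_{m,n}$ are precompact in trace norm. Pass to a subsequence along which, for every $m$,
\[
\gamma_{m,n}\to\gamma_{m,\infty}\ \text{ in trace norm},\qquad\la\psi_n,\dG(Q_m)\psi_n\ra\to N_m .
\]
The numbers $N_m$ increase, and they are bounded by Proposition \ref{prop-N}. By \eqref{traces}, $\|\gamma_{m',\infty}-\gamma_{m,\infty}\|_1\le4|N_{m'}-N_m|^{1/2}$. So $\gamma_{m,\infty}$ converges in trace norm to some $\gamma\ge0$ with $\tr\gamma=1$.

Now choose $n(m)$ increasing sufficiently fast, and write $\psi_m$ for $\psi_{n(m)}$ and $\gamma_m$ for $\gamma_{m,n(m)}$. By \eqref{split}, \eqref{Xm} and Proposition \ref{prop-N}, we can arrange that
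\begin{equation}\label{diag}
\|\gamma_m-\gamma\|_1\to0,\qquad(X_m-X)\psi_m\to0,\qquad\la\psi_m,\dG(Q_m\one_{|k|\le\rho})\psi_m\ra\le C\rho^2+\tfrac1m
\end{equation}
for all dyadic $\rho\le1$. For each $m$ the last requirement involves only finitely many $\rho$.

\emph{Step 3: $\gamma$ is a mixture of eigenvectors.} Since $(H_m-\lambda)\psi_m\to0$, we have $(e^{-itH_m}-e^{-it\lambda})\psi_m\to0$ for every $t$. Taking partial traces and using \eqref{decouple}, we get $\|e^{-itH_m}\gamma_me^{itH_m}-\gamma_m\|_1\to0$. Hence $\gamma$ commutes with $e^{itH}$. The eigenspaces of $\gamma$ for non-zero eigenvalues are finite dimensional. Therefore
\[
\gamma=\sum_ac_a|\vp_a\ra\la\vp_a|,\qquad H\vp_a=\lambda_a\vp_a .
\]
Let $f(t):=\min(1,(t-\lambda)_+)$. By \eqref{decouple} and $L_m\ge0$,
\[
\tr\big(\gamma_mf(H_m)^2\big)\le\|(H_m-\lambda)\psi_m\|^2\to0 .
\]
Thus $\tr(\gamma f(H)^2)=0$, which means that all $\lambda_a\le\lambda$.

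\emph{Step 4: the energy of the escaping photons.} The square roots $\kappa_m:=\gamma_m^{1/2}$ converge to $\kappa:=\gamma^{1/2}$ in Hilbert-Schmidt norm, by the Powers-St{\o}rmer inequality $\|\kappa_m-\kappa\|_2^2\le\|\gamma_m-\gamma\|_1$. By \eqref{energy}, $\|(p^2+H_f+1)\kappa_m\|_2\le C$, and so the same bound holds for $\kappa$. Hence $\|X_m\kappa_m\|_2\le C$ and $\|(X_m-X)\kappa\|_2\to0$. In the Hilbert-Schmidt inner product,
\[
\la\kappa_m,X_m\kappa_m\ra=\la\kappa_m-\kappa,X_m\kappa_m\ra+\la X_m\kappa,\kappa_m\ra\to\sum_ac_a\la\vp_a,X\vp_a\ra .
\]
Together with \eqref{decouple} and \eqref{diag} this gives
\[
\la\psi_m,X\psi_m\ra=\sum_ac_a\la\vp_a,X\vp_a\ra+\la\psi_m,L_m\psi_m\ra+o(1).
\]
For $X=H$ we obtain $\la\psi_m,L_m\psi_m\ra\to\sum_ac_a(\lambda-\lambda_a)$. For $X=H'$ the sum on the right vanishes by \eqref{virial}. This proves \eqref{comm}.

Suppose that the limit in \eqref{comm} is zero. For dyadic $\rho\le1$,
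\[
\dG\big((Q_m-\one_{|k|>\rho})^2\big)\le\dG(Q_m\one_{|k|\le\rho})+\rho^{-1}L_m .
\]
By \eqref{traces} and \eqref{diag}, $\limsup_m\|\gamma(\one_{|k|>\rho},\psi_m)-\gamma\|_1\le C\rho$. This implies \eqref{hard}.
\end{proof}

\section{Point Spectrum and Regular Energies}\label{sec-VI}

If the limit in \eqref{comm} vanishes, only photons of vanishing energy can escape. The next lemma excludes them, one dyadic shell at a time.

\begin{lemma}\label{lem-dyadic}
Let $\vp$ be a normalized eigenvector of $H$ with eigenvalue $\ep\le\nu$. Let $\lambda\le\ep$, let $\psi\in D$ be normalized, and put $\beta:=\|(H-\lambda)\psi\|$. If $0<\sigma\le\rho\le\sigma_*$ and $\rho$ is dyadic, then
\[
\la\vp,\gamma(\one_{|k|>\rho},\psi)\vp\ra^{1/2}\le|\la\vp,\psi\ra|+2\|(1-\Gamma_\sigma)\psi\|+C\big(\rho^{1/2}+\beta/\sigma\big).
\]
\end{lemma}

\begin{proof}
Here $\tau=(g_0,0)$, and we omit it. Let $\xi_\rho:=(\la\Gamma_\rho\vp|\otimes\one)\psi\in\cF(\one_{|k|\le\rho}\fh)$. The left side of the claimed inequality is $\|\xi_\rho\|$. By \eqref{tensor},
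\[
(H_f+\ep-\lambda)\xi_\rho=\big(\la\Gamma_\rho\vp|\otimes\one\big)(H^\rho-\lambda)\psi-\big(\la\Gamma_\rho(H^\rho-\ep)\vp|\otimes\one\big)\psi .
\]
Since $\ep-\lambda\ge0$, Lemma \ref{lem-IR} with $\sigma'=\sigma''=0$ gives $\|H_f\xi_\rho\|\le C(\beta+\rho^{3/2})$.

Let $\xi'$ be the component of $\xi_\rho$ with no photon in the shell $\rho/2<|k|\le\rho$. Then $\|\xi_\rho-\xi'\|\le2\rho^{-1}\|H_f\xi_\rho\|$. Moreover, $\xi'$ is given by the formula for $\xi_{\rho/2}$, with $\Gamma_{\rho/2}\vp$ replaced by $\Gamma_\rho\vp$. So $\|\xi'-\xi_{\rho/2}\|\le C\rho$ by \eqref{soft}. Thus
\[
\|\xi_\rho\|\le\|\xi_{\rho/2}\|+C(\rho^{1/2}+\beta/\rho).
\]
We iterate this down to the dyadic number $\sigma'\in(\sigma/2,\sigma]$ and sum the two geometric series. Finally,
\[
\|\xi_{\sigma'}\|\le|\la\vp,\Gamma_{\sigma'}\psi\ra|+\|(1-\Gamma_{\sigma'})\psi\|\le|\la\vp,\psi\ra|+2\|(1-\Gamma_\sigma)\psi\|.\qedhere
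\]
\end{proof}

\begin{proposition}\label{prop-compact}
Let $\lambda_n\le\lambda\le\nu$, $\lambda_n\to\lambda$ and $0<\sigma_n\to0$. Let $\psi_n\in D$ be normalized, with
\[
\|(H-\lambda_n)\psi_n\|=o(\sigma_n),\qquad(1-\Gamma_{\sigma_n})\psi_n\to0,\qquad\la\psi_n,H'\psi_n\ra\to0 .
\]
Then $H$ has an eigenvector $\vp$ with eigenvalue $\lambda$ such that $\la\vp,\psi_n\ra\not\to0$.
\end{proposition}

\begin{proof}
In Theorem \ref{thm-limit} all $\lambda_a$ must be equal to $\lambda$. Take $\vp=\vp_1$. By \eqref{hard} and Lemma \ref{lem-dyadic}, $\limsup|\la\vp,\psi_n\ra|\ge(c_1-C\rho)^{1/2}-C\rho^{1/2}$ for small dyadic $\rho$. The right side is positive if $\rho$ is small enough.
\end{proof}

\begin{corollary}\label{cor-finite}
The eigenvalues $\ep_j$ of $H$ in $(-\infty,\nu]$ have finite total multiplicity. If $E_{gs}(g_0)\le\nu$, it is one of them.
\end{corollary}

\begin{proof}
Otherwise there are orthonormal eigenvectors $\psi_n$ with eigenvalues $\mu_n\to\lambda$, $\mu_n\le\nu$. Take $\lambda_n=\lambda$ and $\sigma_n=|\mu_n-\lambda|^{1/2}+1/n$. By \eqref{soft} and \eqref{virial}, Proposition \ref{prop-compact} applies. This is impossible, since $\psi_n\to0$ weakly. For the second statement, apply Theorem \ref{thm-limit} at $\lambda=E_{gs}(g_0)$.
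\end{proof}

We now pass to the deformed operators.

\begin{lemma}\label{lem-seq}
Let $\vt_n\downarrow0$, $0\le\sigma_n\le\vt_n^{3/4}$ and $\rRe z_n\le\nu$. Put $A_n:=H^{\sigma_n}_{g_0,i\vt_n}-z_n$. Let $\psi_n\in D$ be normalized, with $\|A_n\psi_n\|=o(\vt_n)$ or $\|A_n^*\psi_n\|=o(\vt_n)$. Then $(z_n)$ is bounded, and
\[
\|(H-\rRe z_n)\psi_n\|=O(\vt_n),\qquad\la\psi_n,H'\psi_n\ra+\vt_n^{-1}\rIm z_n\to0 .
\]
\end{lemma}

\begin{proof}
By \eqref{apriori}, $\|\psi_n\|_D$ is bounded, and hence so is $z_n$. By \eqref{close} and the Cauchy estimates in $\theta$,
\[
H^\sigma_{g_0,\pm i\vt}=H^\sigma_{g_0,0}\mp i\vt H'+O(\vt^2+\vt\sigma^{1/2})
\]
as operators from $D$ to $\cH$. Taking the imaginary part of $\la\psi_n,A_n\psi_n\ra=o(\vt_n)$ gives the second claim. In particular $\rIm z_n=O(\vt_n)$, and so $\|(H^{\sigma_n}_{g_0,0}-\rRe z_n)\psi_n\|=O(\vt_n)$. The first claim now follows from Lemma \ref{lem-IR} and $\sigma_n^{3/2}\le\vt_n$.
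\end{proof}

\begin{corollary}\label{cor-reg}
Let $\delta>0$. For all sufficiently small $\vt>0$, the resolvent set of $H_{g_0,i\vt}$ contains every $z$ with $\rRe z\le\nu$ such that either

(a) $\rIm z\ge\delta\vt$, or

(b) $\rIm z\ge-\delta\vt/2$ and $|\rRe z-\ep_j|\ge\delta$ for all $j$.
\end{corollary}

\begin{proof}
If $z$ is in the spectrum of a closed, densely defined operator $A$, then $A-z$ or its adjoint is not bounded below. So if the claim fails, there are sequences as in Lemma \ref{lem-seq}, with $\sigma_n=0$ and with $z_n$ satisfying (a) for all $n$ or (b) for all $n$. A subsequence of $(\psi_n)$ is a Weyl sequence at $\lambda=\lim\rRe z_n$. The limit in \eqref{comm} is at least $0$ in case (a), and at least $\delta$ in case (b). Both contradict Lemma \ref{lem-seq}.
\end{proof}

\section{Spectrum of $H_{g,i\vt}$ near an Eigenvalue}\label{sec-VII}

Let $\ep<\nu$ be an eigenvalue of $H$, with eigenprojection $P$ of rank $d<\infty$. We consider two cases:
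\begin{itemize}
\item[(A)] $g=g_0$;
\item[(B)] $\ep$ satisfies (Sym), $g\in\CC$ and $|g-g_0|<\vt^2$.
\end{itemize}
We write $R(z):=(H_{g,i\vt}-z)^{-1}$.

\begin{theorem}\label{thm-near}
Let $\vt>0$ be sufficiently small. In both cases there are $z_*\in\CC$ and a projection $P_*$ of rank $d$ such that:

(i) $\ker(H_{g,i\vt}-z_*)=\Ran P_*$, and \eqref{cusp} holds with $b,C$ depending on $\vt$ but not on $g$.

(ii) $(z_*-z)R(z)\to P_*$ strongly if $z\to z_*$ with $\Delta(z)/|z-z_*|$ bounded away from $0$.

(iii) If $g=g_0$, then $z_*=\ep$, and $R(z)$ exists on $\ep+i(0,\infty)$.

(iv) In case (B), $z_*$ and $P_*$ are analytic in $g$.
\end{theorem}

Until Step 3 of the proof, $o(1)$ refers to the limit $\vt\to0$ and is uniform in all other parameters. Define the half-strips
\[
\cU(E,r):=\{E+w-e^{-i\vt}s\,:\,|w|\le r,\ s\ge0\}.
\]
If a projection $\Pi$ commutes with an operator $K$, a bound on $(K-z)^{-1}(1-\Pi)$ includes the statement that $K-z$ is invertible on $\Ran(1-\Pi)$. We begin with the first scale.

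\begin{proposition}\label{prop-first}
Let $\sigma=\vt^{3/4}$ and $K=K^\sigma_{g_0,i\vt}$. There are $c>0$ and, for small $\vt$, a projection $\Pi$ on $\cH_\sigma$ of rank $d$, such that $K':=\ep\Pi+(1-\Pi)K(1-\Pi)$ satisfies
\[
\|\Pi-P\|=o(1),\qquad\|K-K'\|=o(\vt),
\]
\[
\|(K'-z)^{-1}(1-\Pi)\|\le\frac6{c\vt}\quad\text{for }z\in\cU(\ep,c\vt/2).
\]
\end{proposition}

\begin{proof}
Let $\vp_1,\dots,\vp_d$ be an orthonormal basis of $\Ran P$. By \eqref{virial}, $H'\vp_a$ lies in the closure of $\Ran(H-\ep)$. For $u\in D$,
\[
(H_{g_0,\pm i\vt}-\ep)(\vp_a\pm i\vt u)=\pm i\vt\big((H-\ep)u-H'\vp_a\big)+O\big(\vt^2(1+\|u\|_D)\big).
\]
We let $u$ depend on $\vt$ so that $(H-\ep)u\to H'\vp_a$ and $\vt\|u\|_D\to0$. This gives vectors $\vp_a^\pm\to\vp_a$ with $(H_{g_0,\pm i\vt}-\ep)\vp_a^\pm=o(\vt)$. By Lemma \ref{lem-IR} and $\sigma^{3/2}=o(\vt)$, the same holds with $H^\sigma_{g_0,\pm i\vt}$. The projection $\Gamma_\sigma$ commutes with these operators and tends strongly to $\one$. Hence $u^\pm_a:=\Gamma_\sigma\vp_a^\pm$ satisfy
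\[
u_a^\pm\to\vp_a,\qquad(K-\ep)u_a^+=o(\vt),\qquad(K^*-\ep)u_a^-=o(\vt).
\]
After a linear change of the $u_a^+$ by a matrix $\one+o(1)$, we have $\la u_a^-,u_{a'}^+\ra=\delta_{aa'}$. Put $\Pi:=\sum_a|u_a^+\ra\la u_a^-|$. Then $\|\Pi-P\|=o(1)$, and
\[
K-K'=\Pi(K-\ep)+(1-\Pi)(K-\ep)\Pi=o(\vt).
\]

We claim that there is $c>0$ such that, for small $\vt$ and all $z=\ep-e^{-i\vt}s$ with $s\ge0$, the operator $K'-z$ is bounded below by $c\vt$ on $\ker\Pi$, and its adjoint is bounded below by $c\vt$ on $\ker\Pi^*$.

Suppose not. Then there are $\vt_n\downarrow0$, points $z_n=\ep-e^{-i\vt_n}s_n$ and normalized $\psi_n\in\cH_{\sigma_n}$, $\sigma_n=\vt_n^{3/4}$, which satisfy the assumptions of Lemma \ref{lem-seq} and $P\psi_n\to0$. That lemma gives
\[
\la\psi_n,H'\psi_n\ra+s_n\vt_n^{-1}\sin\vt_n\to0 .
\]
By Theorem \ref{thm-limit}, the first term has a non-negative limit along a subsequence. So both terms tend to $0$ along it. Then $\lambda_n:=\rRe z_n\le\ep$ tends to $\ep$. Moreover, $\|(H-\lambda_n)\psi_n\|=O(\vt_n)=o(\sigma_n)$ and $\Gamma_{\sigma_n}\psi_n=\psi_n$. Proposition \ref{prop-compact} now contradicts $P\psi_n\to0$.

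By the claim, $K'-z$ has an inverse of norm at most $(c\vt)^{-1}$ on $\Ran(1-\Pi)$, for $z$ on the half-line $\ep-e^{-i\vt}[0,\infty)$. A Neumann series and $\|1-\Pi\|\le3$ give the bound on $\cU(\ep,c\vt/2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-near}]
Put
\[
\sigma_n:=25^{-n}\vt^{3/4},\qquad r_n:=25^{-n}c\vt/6,\qquad K_n:=K^{\sigma_n}_{g,i\vt},
\]
and write $H^{\sigma}$ for $H^{\sigma}_{g,i\vt}$. The ratio $\sigma_n/r_n$ does not depend on $n$, and it tends to $\infty$ as $\vt\to0$. By Lemma \ref{lem-IR}, for $\sigma'\le\sigma_n$ and $\rRe z\le\nu$,
\begin{equation}\label{kappa}
\|(H^{\sigma'}-H^{\sigma_n})u\|\le\kappa_{n+1}\big(\|(H^{\sigma_n}-z)u\|+r_{n+1}\|u\|\big),
\end{equation}
where $\kappa_{n+1}:=C\sigma_n^{3/2}/r_{n+1}=O(\vt^{1/8}5^{-n})$.

\emph{Step 1: lowering the cut-off.} We construct Riesz projections $P_n$ of $K_n$, of rank $d$, such that with $E_n:=d^{-1}\tr(K_nP_n)$
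\begin{gather}
\|(K_n-z)^{-1}(1-P_n)\|\le24/r_n\quad\text{on }\cU(E_n,2r_n),\label{ind1}\\
\|(K_n-E_n)P_n\|\le r_{n+1}/2 .\label{ind2}
\end{gather}
They will also satisfy $|E_0-\ep|\le r_0$, $\|P_0-P\|=o(1)$ and
\begin{equation}\label{ind3}
\begin{gathered}
|E_{n+1}-E_n|\le r_{n+1},\qquad\|P_{n+1}-P_n\|\le36\kappa_{n+1},\\
\|(K_{n+1}-E_n)P_{n+1}-(K_n-E_n)P_n\|\le36\kappa_{n+1}r_{n+1}.
\end{gathered}
\end{equation}
These bounds imply, uniformly in $n$, that $\|P_n-P\|=o(1)$, $\|P_n\|\le2$ and $|E_n-\ep|\le2r_0$. In particular, all half-strips used below lie in $\{\rRe z\le\nu\}$.

To start, apply Lemma \ref{lem-step} with $\hat K=K'$, $\hat P=\Pi$, $E=\ep$, $r=r_0$ and $W=K_0-K'$. By Proposition \ref{prop-first}, $\|Wu\|\le o(\vt)\|u\|+C\vt^2\|u\|_D$. By \eqref{apriori}, the lemma therefore applies with $\kappa=o(1)$. It gives $P_0$, the bound \eqref{ind1} for $n=0$, and
\begin{equation}\label{N0}
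\|(K_0-\ep)P_0\|=o(r_0).
\end{equation}

Assume now \eqref{ind1} and \eqref{ind2} for $n$. Let $\hat K$ be the restriction of $H^{\sigma_n}$ to $\cH_{\sigma_{n+1}}$. This space is the tensor product of $\cH_{\sigma_n}$ and the Fock space of the shell $\sigma_{n+1}<|k|\le\sigma_n$, and $\hat K=K_n\otimes\one+e^{-i\vt}\one\otimes H_f$. Let $P_\Omega$ be the vacuum projection in the second factor. Then $\hat P:=P_n\otimes P_\Omega$ is $P_n$ extended by zero, and
\[
1-\hat P=(1-P_n)\otimes\one+P_n\otimes P_\Omega^\perp .
\]
Let $z\in\cU(E_n,3r_{n+1})$. The product of $(\hat K-z)^{-1}$ with the first summand is bounded by $24/r_n$, because of \eqref{ind1}. On the range of the second summand $H_f\ge\sigma_{n+1}$. So by \eqref{ind2} the corresponding product is bounded by $2/(\sigma_{n+1}-4r_{n+1})\le1/r_n$. Hence
\[
\|(\hat K-z)^{-1}(1-\hat P)\|\le25/r_n=1/r_{n+1}.
\]
By \eqref{kappa}, Lemma \ref{lem-step} applies with $E=E_n$, $r=r_{n+1}$ and $W=K_{n+1}-\hat K$. It gives $P_{n+1}$, the bounds \eqref{ind3}, and \eqref{ind1} for $n+1$.

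It remains to check \eqref{ind2} at each level. In case (B), Lemma \ref{lem-sym} gives $K_nP_n=E_nP_n$, so there is nothing to prove.

\emph{Step 2: proof of \eqref{ind2} in case (A).} We show inductively that
\begin{equation}\label{pin}
\|(K_n-\ep)P_n\|\le r_{n+1}/6 .
\end{equation}
This implies $|E_n-\ep|\le r_{n+1}/6$, and hence \eqref{ind2}. For $n=0$ it follows from \eqref{N0}.

Let $n\ge1$, and assume \eqref{pin} for all $j<n$, so that $P_n$ has been constructed. Put $M:=r_n^{-1}(K_n-\ep)P_n$. By \eqref{ind2}, \eqref{ind3} and \eqref{pin} at level $n-1$, we have $\|M\|\le\frac12+36\kappa_n+\frac13\le1$. We show that $\|M\|=o(1)$.

Let $j<n$, $y\in[r_{j+1},r_j]$ and $s\ge0$. The point $\ep+iy-e^{-i\vt}s$ belongs to $\cU(E_j,2r_j)$, and its imaginary part is at least $r_{j+1}$. By \eqref{tensor}, \eqref{ind1} and \eqref{pin},
\[
\|(H^{\sigma_j}-\ep-iy)^{-1}\|\le\frac{24}{r_j}+\frac{12}{5r_{j+1}}\le\frac4{r_{j+1}} .
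\]
By \eqref{kappa} with $\sigma'=0$, the resolvent $R(\ep+iy)$ exists and has norm at most $5/r_{j+1}$. For $y\ge r_0$ it exists by Corollary \ref{cor-reg}(a). Hence the Combes identity \eqref{combes} holds at $z:=\ep+ir_n$, and $X:=-ir_nR(z)$ satisfies $\|X\|\le5$.

Let $J:=e^{-\vt T^2}$ and $J_\pm:=U_{\pm i\vt}J=e^{\mp\vt T-\vt T^2}$. These operators are uniformly bounded and tend strongly to $\one$ as $\vt\to0$. By \eqref{combes},
\[
J_-^*XJ_+=J\,(-ir_n)(H-\ep-ir_n)^{-1}J .
\]
Since $H$ is self-adjoint, $-ir_n(H-\ep-ir_n)^{-1}$ is a contraction, and it equals $\one$ on $\Ran P$. Since $P$ has finite rank, it follows that $PXP=P+o(1)$, uniformly in $n$. Therefore $P_nXP_n=P_n+o(1)$.

On the other hand, \eqref{kappa} gives $(H_{g_0,i\vt}-z)P_n=r_n(M-iP_n+o(1))$. We multiply this by $P_nR(z)=ir_n^{-1}P_nX$ and use $M=P_nM$:
\[
P_n=P_nXP_n(iM+P_n)+o(1)=iM+P_n+o(1).
\]
Thus $\|M\|=o(1)$, uniformly in $n$. This proves \eqref{pin} for small $\vt$ and closes the induction. We have also shown that $R(z)$ exists on $\ep+i(0,\infty)$.

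\emph{Step 3: removal of the cut-off.} From now on $\vt$ is fixed, and constants may depend on it. Thus $\kappa_{n+1}\le Cr_n^{1/2}$. By \eqref{ind3}, the limits $z_*:=\lim E_n$ and $P_*:=\lim P_n$ exist, uniformly in $g$, and $|z_*-E_n|\le r_n/24$. The limit $P_*$ is a projection of rank $d$. If $g=g_0$, then $z_*=\ep$ by \eqref{pin}, which completes (iii). In case (B), the contour defining $P_n$ can be kept fixed locally in $g$. So $P_n$ and $E_n$ are analytic in $g$, and (iv) follows.

The operators $(K_n-z_*)P_n$ tend to $0$ by \eqref{ind2}. By \eqref{ind3}, consecutive ones differ by $O(r_n^{3/2})$. Hence
\begin{equation}\label{rate}
\|(K_n-z_*)P_n\|\le Cr_n^{3/2}.
\end{equation}
With \eqref{kappa} this gives $\|(H_{g,i\vt}-z_*)P_n\|\to0$. Since $H_{g,i\vt}$ is closed, $(H_{g,i\vt}-z_*)P_*=0$.

Let $|z-z_*|\le r_n$ and $\Delta:=\Delta(z)\ge C_1r_n^{3/2}$, with $C_1$ large. By \eqref{tensor}, \eqref{ind1} and \eqref{rate},
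\begin{equation}\label{expand}
(H^{\sigma_n}-z)^{-1}=P_n\otimes(z_*+e^{-i\vt}H_f-z)^{-1}+O\big(r_n^{-1}+r_n^{3/2}\Delta^{-2}\big).
\end{equation}
Since $\Delta\le r_n$, this operator is $O(\Delta^{-1})$. By \eqref{kappa},
\[
\|(H_{g,i\vt}-H^{\sigma_n})(H^{\sigma_n}-z)^{-1}\|\le Cr_n^{3/2}/\Delta\le1/2 .
\]
So $R(z)$ exists, is $O(\Delta^{-1})$, and is also given by the right side of \eqref{expand}. Choosing $n$ with $r_{n+1}<|z-z_*|\le r_n$, we obtain \eqref{cusp}.

For (ii), choose instead $n$ with $r_{n+1}<|z-z_*|^{4/5}\le r_n$. Then
\[
(z_*-z)R(z)=P_n\otimes(z_*-z)(z_*+e^{-i\vt}H_f-z)^{-1}+O(|z-z_*|^{1/5}).
\]
The first term is uniformly bounded and coincides with $P_n$ on $\cH_{\sigma_n}$. Since $\Gamma_{\sigma_n}\to\one$ strongly, (ii) follows. Finally, if $(H_{g,i\vt}-z_*)u=0$, then $u=(z_*-z)R(z)u\to P_*u$. This completes (i).
\end{proof}

\section{Proof of Theorems \ref{thm-1} and \ref{thm-2}}\label{sec-VIII}

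By Corollary \ref{cor-finite}, applied with a larger $\nu$, we may increase $\nu$ slightly without adding eigenvalues. So we assume that $\nu$ is not an eigenvalue of $H$.

\begin{proof}[Proof of Theorem \ref{thm-1}]
Take $g_0=g$. Part (iii) is Theorem \ref{thm-near} in case (A).

To prove (ii), fix a small $\vt$ and apply Theorem \ref{thm-near} at $\ep_j$ twice, with the angles $2\vt$ and $\vt/2$. Let $b$ be small, and in particular smaller than half the distance between any two of the points $\ep_j$ and $\nu$. By \eqref{cusp} and Theorem \ref{thm-near}(iii), the identity \eqref{combesF} holds for both angles in the upper half of the disc $|z-\ep_j|<b$. Within this disc, the first angle continues $F_g$ to the sector $-3\vt/2<\arg(z-\ep_j)<\pi$. The second continues it to the sector $0<\arg(z-\ep_j)<2\pi-3\vt/4$. Together they continue $F_g$ to the slit disc
\[
0<|z-\ep_j|<b,\qquad-\vt<\arg(z-\ep_j)<2\pi-\vt .
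\]
By Theorem \ref{thm-near}(ii), $(\ep_j-z)F_g(z)$ has a limit at $\ep_j$ in each of the two sectors. Both limits can be computed along $\ep_j+i(0,\infty)$, where the spectral theorem gives $\la\Psi,\one_{\{\ep_j\}}(H^{SM}_g)\Phi\ra$.

Next use Corollary \ref{cor-reg}(b), with $b/2$ in place of $\delta$ and with an angle $\vt'$ as small as is needed there. By \eqref{combesF}, for some $\delta'>0$ the function $F_g$ continues to a neighbourhood of
\begin{equation}\label{away}
\{\rRe z\le\nu,\ \rIm z\ge-\delta',\ |\rRe z-\ep_j|\ge b/2\text{ for all }j\}.
\end{equation}
Let $\delta<\min(\delta',\frac b4\tan(\vt/2))$. In $\{\rIm z>-\delta\}$ we use the first continuation where $|\rRe z-\ep_j|<3b/4$ for some $j$, and the second where $|\rRe z-\ep_j|>b/2$ for all $j$. The overlaps are vertical half-strips which meet $\CC^+$ and avoid the cuts. So the continuations agree there, and they define an analytic function on \eqref{domain}. This proves (ii).

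By (ii), $F_g$ is bounded near every compact subinterval of $(-\infty,\nu)$ that contains no eigenvalue. Since $\cD$ is dense, the spectrum in such an interval is purely absolutely continuous \cite[Theorem XIII.20]{RS}. Together with Corollary \ref{cor-finite} this proves (i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-2}]
Fix a small $\vt$, and let $\ep(g):=z_*$ be given by Theorem \ref{thm-near} in case (B). This function is analytic, $\ep(g_0)=\ep$, and (i) holds. We check at the end that it does not depend on $\vt$.

By \eqref{cusp}, we can decrease $b$, independently of $g$, so that the spectrum of $H_{g,i\vt}$ in the disc $|z-\ep(g)|\le b$ lies in $S_g$. The segment from $\ep+i$ to $\ep+ib/2$ lies in the resolvent set for $g=g_0$, and hence for $g$ near $g_0$. Let $g$ be real and near $g_0$. Then \eqref{combesF} holds near $\ep+ib/2$. By Theorem \ref{thm-near}(ii), the right side of \eqref{combesF}, multiplied by $\ep(g)-z$, converges to
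\[
\la\Psi_{g,-i\vt},P_*\Phi_{g,i\vt}\ra
\]
as $z\to\ep(g)$ outside $S_g$. This form has rank at most $d$ and is continuous in $g$. At $g=g_0$ it equals $\la\Psi,\one_{\{\ep\}}(H^{SM}_{g_0})\Phi\ra$. So its rank is $d$ for $g$ near $g_0$.

Suppose that $\rIm\ep(g)>0$. Then \eqref{combesF} holds along the segment from $\ep+ib/2$ to $\ep(g)$, and for some $\Psi,\Phi$ the function $F_g$ is unbounded near a point of $\CC^+$. This is impossible. Hence $\rIm\ep(g)\le0$, and $S_g\setminus\{\ep(g)\}$ lies in the open lower half-plane. So \eqref{combesF} gives the continuation claimed in (ii). Absolute continuity follows as before. If $\ep(g)$ is real, the limiting form is $\la\Psi,\one_{\{\ep(g)\}}(H^{SM}_g)\Phi\ra$ by the spectral theorem, so $\ep(g)$ is an eigenvalue of multiplicity $d$. This proves (ii).

For (iii), note that $E_{gs}(g)\to\ep$ as $g\to g_0$, by \eqref{close}. Suppose that $E_{gs}(g)\ne\ep(g)$. By (ii), the spectral measure of every $\Psi\in\cD$ has a real analytic density on a fixed interval around $E_{gs}(g)$. The density vanishes to the left of $E_{gs}(g)$, and so on the whole interval. This is impossible, because $E_{gs}(g)$ belongs to the spectrum.

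For (iv), note that the part of \eqref{away} with $\rRe z\ge E_{gs}(g_0)-1$ and $\rIm z\le1$ is compact. So it stays in the resolvent set of $H_{g,i\vt'}$ for $g$ near $g_0$. To the left of it $F_g$ is analytic anyway. We glue these continuations to those of (ii), exactly as in the proof of Theorem \ref{thm-1}.

Finally, let $\tilde\ep(g)$ and $\tilde S_g$ be obtained from another small angle. Suppose that $\tilde\ep(g)\ne\ep(g)$ for a real $g$ close to $g_0$, and say $\rIm\ep(g)\ge\rIm\tilde\ep(g)$. A short vertical segment from $\CC^+$ down to $\ep(g)$ avoids $\tilde S_g$, and it meets $S_g$ only at its endpoint. The two continuations of $F_g$ agree on it. One of them is bounded there and, for suitable $\Psi,\Phi$, the other is not. This is a contradiction. Hence $\tilde\ep(g)=\ep(g)$ for real $g$ near $g_0$, and by analyticity also for complex $g$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-H}]
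Let $E^0(g)$ be the bottom of the spectrum of \eqref{Hsm} with $V=0$. Since $V\to0$ at infinity, $\Sigma(g)\ge E^0(g)$. By \cite[Theorem 3.1]{GLL}, for every $g$ the difference $E^0(g)-E_{gs}(g)$ is at least the binding energy of the atom without the field. (The Gaussian cut-off is admissible there; see \cite[Section 2]{GLL}.) So $E_{gs}(g)<\Sigma(g)$, and $E_{gs}(g)$ is an eigenvalue. It is simple for every $g$, because in the absence of spin the semigroup of \eqref{Hsm} is positivity improving in a suitable representation \cite{Hi1,Matte}. Now apply Theorem \ref{thm-2}(iii) at each $g_0\in\RR$.
\end{proof}

\section{Appendix A. A Perturbation Lemma}

\begin{lemma}\label{lem-step}
Let $\hat K$ be a closed operator, and let $\hat P$ be a projection of rank $d$ which commutes with it. Let $W$ be defined on the domain of $\hat K$, and let $\kappa<1/36$. Assume that $\|\hat P\|\le2$, that $\|(\hat K-E)\hat P\|\le r/2$, and that for $z\in\cU(E,3r)$
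\[
\|(\hat K-z)^{-1}(1-\hat P)\|\le1/r,\qquad\|Wu\|\le\kappa\big(\|(\hat K-z)u\|+r\|u\|\big).
\]
Then the spectrum of $K:=\hat K+W$ in $\cU(E,3r)$ lies in the disc $|z-E|<r$. The corresponding Riesz projection $\tilde P$ has rank $d$, and
\begin{gather*}
\|\tilde P-\hat P\|\le36\kappa,\qquad\|(K-E)\tilde P-(\hat K-E)\hat P\|\le36\kappa r,\\
\|(K-z)^{-1}(1-\tilde P)\|\le24/r\quad\text{on }\cU(E,3r).
\end{gather*}
\end{lemma}

\begin{proof}
Let $z\in\cU(E,3r)$ and $|z-E|\ge r$. Then $\|(\hat K-z)^{-1}\hat P\|\le4/r$. Hence $\|(\hat K-z)^{-1}\|\le5/r$ and $\|W(\hat K-z)^{-1}\|\le6\kappa<1/6$. The Neumann series gives
\[
\|(K-z)^{-1}\|\le6/r,\qquad\|(K-z)^{-1}-(\hat K-z)^{-1}\|\le36\kappa/r .
\]
We integrate the difference of the resolvents, and its product with $z-E$, over the circle $|z-E|=r$. This gives the first two bounds. The ranks of $\tilde P$ and $\hat P$ agree because $36\kappa<1$. Since $\|1-\tilde P\|\le4$, the last bound holds for $|z-E|\ge r$. Inside the circle $(K-z)^{-1}(1-\tilde P)$ is analytic, and the maximum principle applies.
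\end{proof}

\section{Appendix B. Symmetries}

The following argument is adapted from \cite{HL1}.

\begin{lemma}\label{lem-sym}
Let $\ep$ satisfy (Sym). If $\tilde P$ is a Riesz projection of $K=K^\sigma_\tau$ with $\|\tilde P-P\|\le1/4$, then $K$ is a multiple of the identity on $\Ran\tilde P$.
\end{lemma}

\begin{proof}
The map $\tilde P:\Ran P\to\Ran\tilde P$ is bijective. This settles the case $d=1$. A rotation leaving $V$ invariant commutes with $Y$, $\Gamma_\sigma$ and $H^\sigma_\tau$, and hence with $P$ and $\tilde P$. So $\Ran\tilde P$ is irreducible if $\Ran P$ is, and Schur's lemma applies.

For a Kramers doublet, let $\Theta$ be the antiunitary time reversal operator. On $\cH_p$ it acts by complex conjugation followed by the second Pauli matrix in each spin. On each photon, viewed as a transversal vector field, it acts by $f(k)\mapsto-\overline{f(-k)}$. Then $\Theta^2=(-1)^N=-1$. Conjugation by $\Theta$ changes the signs of $p_l$, $\boldsymbol\sigma_j$, $Y$ and $\phi(\one_{|k|>\sigma}G_l)$. It fixes $\phi(\one_{|k|>\sigma}G_0)$, $H_f$, $\Gamma_\sigma$ and $U_\theta$. Hence $\Theta$ commutes with $H^\sigma_\tau$ for real $\tau$, and by analyticity $\Theta K=K^\sigma_{\bar\tau}\Theta=K^*\Theta$.

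The bilinear form $\{u,v\}:=\la\Theta u,v\ra$ is therefore antisymmetric and satisfies $\{Ku,v\}=\{u,Kv\}$. Thus $\{u,Ku\}=0$. For a normalized $\vp\in\Ran P$ we have $\Theta\vp\in\Ran P$ and $\{\vp,\Theta\vp\}=1$, so that $\{\tilde P\vp,\tilde P\Theta\vp\}\ne0$. Hence the form is non-degenerate on the two-dimensional space $\Ran\tilde P$. There $\{u,Ku\}=0$ means that $Ku$ is parallel to $u$ for every $u$.
\end{proof}

\section{Supplement: Facts about the Fock Space}

\textit{Relative bounds}. If $a^\#$ stands for $a$ or $a^*$, then (see e.g.\ \cite{HH1})
\begin{equation}\label{std}
\begin{gathered}
\|a^\#(f)(H_f+1)^{-1/2}\|\le C\|f\|_\omega,\\
\|a^\#(f)a^\#(f')(H_f+1)^{-1}\|\le C\|f\|_\omega\|f'\|_\omega .
\end{gathered}
\end{equation}
For coupling functions depending on $x$ we apply these bounds pointwise in $x$. Matrix-valued coupling functions are treated entry by entry.

\textit{Partial traces}. An orthogonal projection $q$ on $\fh$ gives a factorization
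\begin{equation}\label{fact}
\cH=\cH(q)\otimes\cF(q^\perp\fh),\qquad\cH(q):=\cH_p\otimes\cF(q\fh).
\end{equation}
We identify $\cH(q)$ with the subspace of $\cH$ on which the second factor is in the vacuum. The operator $\gamma(q,\psi)$ is the partial trace of $|\psi\ra\la\psi|$ over the second factor, extended to $\cH$ by zero. If $q$ and $q'$ commute and $\|\psi\|=1$, then
\begin{equation}\label{traces}
\|\gamma(q,\psi)-\gamma(q',\psi)\|_1\le4\,\big\la\psi,\dG\big((q-q')^2\big)\psi\big\ra^{1/2}.
\end{equation}
Indeed, let $\psi'$ be the component of $\psi$ with no photon in the range of the projection $(q-q')^2$. The two partial traces of $|\psi'\ra\la\psi'|$ coincide. Moreover, $\|\psi-\psi'\|^2\le\la\psi,\dG((q-q')^2)\psi\ra$. It remains to note that $\|\,|\psi\ra\la\psi|-|\psi'\ra\la\psi'|\,\|_1\le2\|\psi-\psi'\|$, and that partial traces do not increase the trace norm.

\textit{Pull-through formula}. Let $\pi_l:=p_l+g_0\phi(G_l)$ and
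\begin{equation}\label{v}
v(k):=g_0\sum_l\big(2G_l(x,k)\pi_l-i\partial_lG_l(x,k)\big)+g_0G_0(x,k).
\end{equation}
If $\psi\in D$ and $H\psi\in D$, then for almost every $k$ we have $a(k)\psi\in D$ and
\begin{equation}\label{pull}
(H+|k|)\,a(k)\psi=a(k)H\psi-v(k)\psi .
\end{equation}
To see this, let $u\in D$ have finitely many photons, and let $f$ be bounded with compact support in $\{k\ne0\}$. The canonical commutation relations give
\[
[H,a^*(f)]u=a^*(|k|f)u+\int f(k)v(k)^*u\,dk .
\]
Take the inner product with $\psi$. Since $f$ is arbitrary,
\[
\la(H+|k|)u,a(k)\psi\ra=\la u,a(k)H\psi-v(k)\psi\ra
\]
for almost every $k$, simultaneously for all $u$ in a countable core of $H$. As $H$ is self-adjoint, \eqref{pull} follows.

\end{document}
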